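# A Classification of Distributional Limits for Empirical Optimal Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which laws can arise as distributional limits of the empirical optimal transport (OT) cost between two samples of equal size. The spaces, the measurable cost, the two measures and the centering are arbitrary and may change with the sample size. If single observations are negligible in a jackknife sense, then every limit law is that of a *supremum of a Gaussian process*, or equivalently of a convex function of one normal variable. Conversely, all these laws occur. No Donsker property, entropy bound, uniqueness of potentials or restriction on the dimension is needed, and the result also applies at the finer scales that appear under the null hypothesis. As consequences, we show that asymptotic normality is decided by the third moment alone, that matching tests have monotone local power, and that the squared Wasserstein distance between two samples from an infinite-dimensional Gaussian law is asymptotically normal.

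The proof has two parts. An exchange property of optimal matchings makes the second differences of the averaged cost almost positive semi-definite. An *Ehrhard inequality on Poisson space* then turns this discrete convexity into Gaussian convexity of the limit.

**Keywords:** Central limit theorem, optimal transport, optimal matching, Ehrhard inequality, discrete convexity, Poisson functionals

**MSC 2020:** Primary 60F05, 62E20; Secondary 49Q22, 60E15, 60G55, 62G10

## 1 Introduction

Tests and confidence statements based on optimal transport require the law of the empirical OT cost. Let $\mu$ and $\nu$ be probability measures on Polish spaces $\mathcal X$ and $\mathcal Y$, and let $c\colon\mathcal X\times\mathcal Y\to\mathbb R$ be measurable. For independent observations $X_1,X_2,\ldots\sim\mu$ and $Y_1,Y_2,\ldots\sim\nu$, transport between the empirical measures is a matching problem,
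$$M_n:=n\,\mathrm{OT}_c(\hat\mu_n,\hat\nu_n)=\min_{\pi}\sum_{i=1}^n c(X_i,Y_{\pi(i)}),$$
where $\pi$ ranges over permutations. We ask what the limit laws of
$$T_n:=(M_n-a_n)/b_n,\qquad a_n\in\mathbb R,\ b_n>0,$$
can be.

So far, limit laws have been found one setting at a time. On the real line and under the null $\mu=\nu$, they are integrals of powers of a Brownian bridge (del Barrio et al., 1999, 2005). On finite and countable spaces they are suprema of Gaussian vectors over the Kantorovich potentials (Sommerfeld and Munk, 2018; Tameling et al., 2019). Hundrieser et al. (2022), whose work is our starting point, obtain such suprema in a unified way when the $c$-concave functions form a Donsker class. They also show that this condition fails for the uniform law on $[0,1]^d$ and quadratic cost once $d\ge4$.

Less is known outside the Donsker regime. With centering at the mean and unique potentials, the limit at scale $b_n=\sqrt n$ is normal (del Barrio and Loubes, 2019; del Barrio et al., 2024), but it degenerates under the null. Finding the null limits is Problem 3 in del Barrio et al. (2025). Feng and Mordant (2026) and Feng (2026) recently solved it for the quadratic cost between a uniform sample on the flat torus and the uniform law. The limit is a weighted sum of centered exponentials for $d=2,3$ and is normal for $d\ge4$. Mordant (2026) proved normality for the assignment problem with independent uniform costs. These proofs use the geometry or the exact solvability of the model.

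All these limits have the law of
$$\psi(Z),\qquad Z\sim\mathcal N(0,1),\quad \psi\colon\mathbb R\to\mathbb R\text{ convex and non-decreasing}.\tag{1.1}$$
By the inequality of Ehrhard (1983), the laws (1.1) are exactly those of almost surely finite suprema of countably indexed, not necessarily centered Gaussian processes. We show that for optimal matching this form is forced.

As for sums of independent variables, no single observation may dominate. Put
$$J_k:=M_k-M_{k-1}-\mathbb E[M_n-M_{n-1}],\qquad \Delta_r:=\max\big(\|J_n\|_{L^r},\|J_{n-1}\|_{L^r}\big).$$
Then $V_n:=\sqrt n\,\Delta_2$ is the jackknife scale of $M_n$. Our only assumption is the following.

**(J)** For some $r=r_n\in[4,\infty)$ we have $c\in L^r(\mu\otimes\nu)$, and $\varepsilon_n:=n^{2/r}\Delta_r$ satisfies $\varepsilon_nV_n^6=o(b_n^7)$.

For a bounded cost, (J) holds for *all* measures as soon as $b_n/n^{3/7}\to\infty$. It also holds at the jackknife scale whenever that scale diverges, however slowly (Section 5.1).

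Our main result (Theorem 2.1) is that under (J) every limit law of $T_n$ has the form (1.1). Every such law occurs, already for Wasserstein costs in the plane (Theorem 5.2). Thus high or infinite dimension, irregular costs and non-unique potentials create no further limit laws. The theorem does not assert that $T_n$ converges, and it concerns atoms of equal mass (Remark 2.2).

Section 2 proves the main result. Section 3 derives two criteria for normality, and Section 4 treats the level and power of tests. Section 5 contains examples. Two lemmas on controlled Poisson processes are proved in the Appendix.

**Notation.** All of $\mathcal X,\mathcal Y,\mu,\nu,c$ may depend on $n$, and $n$ may be restricted to a subsequence. We write $\Phi$ for the standard normal distribution function, with $\Phi^{-1}(0)=-\infty$ and $\Phi^{-1}(1)=\infty$. The notation $T_n\Rightarrow F$ means convergence in distribution in $[-\infty,\infty]$ to a limit with distribution function $F$. Constants $C$ do not depend on $n$. A function $H$ on $\mathbb R^N$ is $\kappa$-semi-concave if $H-\kappa|\cdot|^2$ is concave.

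## 2 Limit Laws for Empirical Optimal Matching

Besides the two-sample problem we treat the *one-sample problem* in which $Y_1,\dots,Y_n$ are deterministic and $\nu=\hat\nu_n$. There we put $\Delta_r:=\|M_n-\mathbb E[M_n\mid X_1,\dots,X_{n-1}]\|_{L^r}$.

Let $E$ be the disjoint union of $\mathcal X$ and $\mathcal Y$, or $E=\mathcal X$ in the one-sample problem. A *score* is a sequence of functions $g=g_n$ on $E$ that are centered and bounded in $L^2$ under each sampled measure and satisfy $\|g\|_\infty=o(\sqrt n)$. Under $\mathbb P_g$, each sampled measure is multiplied by the density $1+g/\sqrt n$. The likelihood ratio of the samples has bounded second moment. Hence, for events $A_n$ depending on the samples and on independent auxiliary variables,
$$\mathbb P(A_n)\to0\quad\text{implies}\quad\mathbb P_g(A_n)\to0.\tag{2.1}$$

### 2.1 Main Result

**Theorem 2.1.** *Consider the one-sample or the two-sample problem, and assume (J).*

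*(i) (Limit laws) If $T_n$ converges in distribution to a real random variable, then the limit law has the form (1.1).*

*(ii) (Local alternatives) Let $g_{-1},g_1$ be scores and $g_0=(g_{-1}+g_1)/2$. Suppose that $T_n\Rightarrow F_j$ under $\mathbb P_{g_j}$ for $j=-1,0,1$. If $F_{-1}(z_{-1})>0$, $F_1(z_1)>0$ and $z_0=(z_{-1}+z_1)/2$, then*
$$\Phi^{-1}(F_0(z_0))\ \ge\ \tfrac12\Phi^{-1}(F_{-1}(z_{-1}))+\tfrac12\Phi^{-1}(F_1(z_1)).\tag{2.2}$$

*Proof.* We combine Theorems 2.4 and 2.5 below. Rescale $c$ so that $b_n=1$. If $V_n\to0$ along a subsequence, the Efron–Stein inequality and (2.1) show that the three limits are the same Dirac measure, and (2.2) is trivial. So assume $\inf_nV_n>0$.

We may take the spaces to be finite. Indeed, replace $c$ and the $g_j$ by their conditional expectations given finite partitions of $\mathcal X$ and $\mathcal Y$. By martingale convergence, the partitions can be chosen so that each $M_k$, $k\le n$, changes by at most $n^{-2}$ in $L^r$. Since $\Delta_r\ge\Delta_2=V_n/\sqrt n$, Assumption (J) persists. By (2.1), the limits are unchanged.

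Let $f$ and $\eta$ be as in Theorem 2.4. Under $\mathbb P_{g_j}$, the process $\eta$ has intensity $(1+h_j)\lambda$ with $h_j=g_j/\sqrt n$, and $f(\eta)+\mathbb EM_n-a_n\Rightarrow F_j$ by (2.1). The bounds in Theorem 2.4 give
$$(1+\mathsf V(f))^5\mathsf L(f)^2\le C\varepsilon_nV_n^6\to0,\qquad \mathsf K(f)\to0.$$
Theorem 2.5 now yields (ii).

For (i), take $g_j=0$ and call the limit $F$. If $F(z_1)=1$ for some $z_1$, then repeated bisection in (2.2) and right-continuity give $F(z)=1$ whenever $F(z)>0$, so the limit is constant. Otherwise $\Phi^{-1}\circ F$ is finite, monotone and midpoint concave on $\{F>0\}$, and hence concave there. Then $\psi(u):=\inf\{z:F(z)\ge\Phi(u)\}$ is convex, and $\psi(Z)$ has distribution function $F$. ∎

**Remark 2.2 (Scope).** Equal masses are used in Lemma 2.3. We do not know whether Theorem 2.1 extends to unequal sample sizes, or to one sample against a general $\nu$. We do not claim that the exponents in (J) are optimal.

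### 2.2 Discrete Convexity of the Matching Cost

Let $E$ be a finite set with weights $\lambda_x>0$, and write $\|v\|_q^q=\sum_x\lambda_x|v(x)|^q$. Let $\eta\sim\mathrm{Poi}(\lambda)$ be a Poisson process on $E$, viewed as a random multiset. For a function $H$ of multisets with values in a Euclidean space, put
$$D_xH(S):=H(S+x)-H(S),\qquad DH[v]:=\sum_x\lambda_xv(x)D_xH.$$
We regard $DH$ as another function with values in a Euclidean space, with norm $|DH|^2=\sum_x\lambda_x|D_xH|^2$. Define
$$\mathsf V(H)^2:=\mathbb E\sum_x\lambda_x|D_xH(\eta)|^2,\qquad \mathsf L(H)^4:=\mathbb E\sum_x\lambda_x|D_xH(\eta)|^4.$$
For real-valued $f$, we measure the failure of convexity by
$$\kappa_f(S):=\sup\big\{-D^2f(S)[v,v]:\ \|v\|_2\le1,\ \|v\|_\infty\le1\big\},\qquad \mathsf K(f)^2:=\mathbb E\,\kappa_f(\eta)^2.$$

The combinatorial input is the exchange property of valuated matroids (Dress and Wenzel, 1992). Its link with tree metrics and semi-definite matrices is known (Hirai and Murota, 2004; Brändén and Huh, 2020), and Dughmi et al. (2011) use the same kind of convexity for Poisson averages of matroid rank functions. We prove the version that we need.

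Fix $n$ columns, $n-2$ rows, and finitely many *extra rows*, one of which is called $o$. The costs of extra rows may be $+\infty$. For distinct extra rows $e,e'$, let $k(e,e')$ be the optimal cost after adding $e$ and $e'$, and assume it is finite. For a constant $k_0$ put
$$G(e,e'):=k(e,e')-k(e,o)-k(e',o)+k_0,\qquad \Gamma:=\max_{e\ne e'}|G(e,e')|.$$
Here and below, $e$ and $e'$ range over the extra rows other than $o$.

**Lemma 2.3.** *For all real weights $w_e$,*
$$\sum_{e\ne e'}w_ew_{e'}G(e,e')\ \ge\ -\Gamma\Big(\big(\sum_ew_e\big)^2+\sum_ew_e^2\Big).$$

*Proof.* Superimpose optimal matchings for $\{e_1,e_2\}$ and $\{e_3,o\}$, where the four rows are distinct. The alternating path starting at $e_1$ enters rows along edges of the second matching, so it ends at $e_3$ or at $o$. Exchanging the edges of this path gives
$$k(e_1,e_2)+k(e_3,o)\ge\min\big(k(e_3,e_2)+k(e_1,o),\ k(e_1,e_3)+k(e_2,o)\big).$$
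This says that $G(e_1,e_2)\ge\min(G(e_3,e_2),G(e_1,e_3))$. So for every $t$, the relation "$e=e'$ or $G(e,e')>t$" is an equivalence relation. Therefore $\sum_{e\ne e'}w_ew_{e'}1\{G(e,e')>t\}\ge-\sum_ew_e^2$. Integrating over $t\in(-\Gamma,\Gamma)$ gives the claim. ∎

**Theorem 2.4 (Asymptotic convexity).** *Let $\mathcal X,\mathcal Y$ be finite, and assume (J) with $b_n=1$ and $\inf_nV_n>0$. Put $\tau:=\varepsilon_n^{1/3}$. Let $\lambda$ equal $(1-\tau)n\mu$ on $\mathcal X$ and, for two samples, $(1-\tau)n\nu$ on $\mathcal Y$. Realize $\eta\sim\mathrm{Poi}(\lambda)$ by taking initial segments of the sequences of observations, of independent $\mathrm{Poi}((1-\tau)n)$ lengths. Define*
$$f(S):=\mathbb E[M_n\mid\text{the samples begin with }S]-\mathbb EM_n$$
*if $S$ has at most $n$ points in each space, and $f(S):=0$ otherwise. Then $f(\eta)-(M_n-\mathbb EM_n)\to0$ in probability, and*
$$\mathsf V(f)\le CV_n,\qquad \mathsf L(f)^2\le C\varepsilon_nV_n,\qquad\mathsf K(f)\to0.$$

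*Proof.* *Step 1. Irregular lengths.* We have $\varepsilon_n\to0$ and $\varepsilon_n\ge V_n/\sqrt n$, so $\tau\ge n^{-1/6}/C$. Call the lengths *regular* if they lie in $[(1-2\tau)n,(1-\tau/2)n]$. They are irregular with probability at most $C\exp(-n^{2/3}/C)$.

Integrating out one observation changes $M_n$ by at most $2\Delta_q$ in $L^q$. For two samples this holds because $M_{n-1}$ does not depend on $(X_n,Y_n)$. Hence $\|M_n-\mathbb EM_n\|_{L^q}\le4n\Delta_q$. Conditionally on the lengths, the same bound holds for $f$ evaluated at $\eta$ plus up to two new observations. Irregular lengths therefore contribute $o(\Delta_2)$ to $\mathsf V(f)$ and $\mathsf K(f)$, and $o(\Delta_4)$ to $\mathsf L(f)$. From now on we condition on regular lengths.

*Step 2. First differences.* At most $4\tau n$ observations are not in $\eta$. By the Efron–Stein inequality, $M_n-\mathbb EM_n-f(\eta)$ has second moment at most $16\tau V_n^2=16(\varepsilon_nV_n^6)^{1/3}\to0$. Jensen's inequality gives $\mathsf V(f)^2\le Cn\Delta_2^2$ and $\mathsf L(f)^4\le Cn\Delta_4^4$. Splitting the fourth moments at the level $\varepsilon_n$ yields
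$$n\Delta_4^4\le\varepsilon_n^2V_n^2+n\varepsilon_n^{4-r}\Delta_r^r=\varepsilon_n^2V_n^2+\varepsilon_n^4/n\le C\varepsilon_n^2V_n^2.$$

*Step 3. Second differences for two samples.* Fix $S$, and let $\mathbb E_S$ and $\|\cdot\|_S$ denote expectation and $L^2$ norm given $\eta=S$. Put $\ell:=\lfloor\tau n/4\rfloor$ and $I:=\{n-\ell-1,\dots,n-2\}$. For large $n$, no observation with index in $I\cup\{n-1,n\}$ belongs to the initial segments.

Let $v$ be as in the definition of $\kappa_f$. Since $x\mapsto D_xD_yf(S)$ is centered under $\mu$ and under $\nu$, we may center $v$ on each space. Afterwards $|v|\le2$ and $\mu(v^2)+\nu(v^2)\le2/n$. For distinct $i,j\in I$ and $k\in\{n-2,n-1,n\}$ put
$$A_k:=\mathbb E_S[v(X_i)v(X_j)M_k],\quad B_k:=\mathbb E_S[v(X_i)v(Y_j)M_k],\quad A'_k:=\mathbb E_S[v(Y_i)v(Y_j)M_k].$$
Then
$$D^2f(S)[v,v]=(1-\tau)^2n^2(A_n+2B_n+A'_n).\tag{2.3}$$

Apply Lemma 2.3 with columns $Y_1,\dots,Y_n$ and fixed rows $X_1,\dots,X_{n-2}$. Let $\bar j$ be the extra row with cost $0$ in column $j$ and $+\infty$ elsewhere. Adding $\bar j$ deletes $Y_j$. Take $o=\bar n$ and $k_0=M_{n-2}$. The other extra rows are

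- the observations $X_{n-1},\dots,X_{n+\ell-2}$, with weights $v(X_i)$, and
- the rows $\bar j$ for $j\in I$, with weights $-v(Y_j)$.

A term of $G(e,e')$ contributes to $\mathbb E_S[w_ew_{e'}G(e,e')]$ only if it depends on both observations in the weights. For $(X_i,X_{i'})$ this leaves $k(X_i,X_{i'})$, which gives $A_n$. For $(X_i,\bar j)$ it leaves $-k(X_i,o)$, which gives $B_{n-1}$. For $(\bar j,\bar j')$ it leaves $k_0$, which gives $A'_{n-2}$. The weights are independent, centered and bounded, with total variance at most $1$. So Lemma 2.3 and the Cauchy–Schwarz inequality give
$$\ell(\ell-1)(A_n+A'_{n-2})+2\ell^2B_{n-1}\ge-C\|\Gamma\|_S.\tag{2.4}$$

It remains to equalize the sample sizes. We have $B_n-B_{n-1}=\mathbb E_S[v(X_i)v(Y_j)J_n]$ for all $i,j\in I$. The $\ell^2$ products $v(X_i)v(Y_j)$ are orthogonal, with norms at most $2/n$. Summing over them gives $\ell^2|B_n-B_{n-1}|\le C\|J_n\|_S$. In the same way, $\ell^2|A'_n-A'_{n-2}|\le C\|J_n+J_{n-1}\|_S$. Also $B_n=\mathbb E_S[v(X_n)v(Y_n)J_n]$, so $\ell|B_n|\le C\|J_n\|_S$. Together with (2.3) and (2.4), these bounds give
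$$\kappa_f(S)\le C\tau^{-2}\big(\|\Gamma\|_S+\|J_n\|_S+\|J_{n-1}\|_S\big).$$

Each $G(e,e')$ is a signed sum of at most four variables distributed as $J_n$ or $J_{n-1}$. If $e$ is an observation, write
$$G(e,e')=[k(e,e')-k(e',o)]-[k(e,o)-k_0].$$
Each bracket is then the effect of adding one row and one column, and the two centering constants cancel. If $e$ and $e'$ are both deletions, each bracket compares two problems of size $n-2$ that arise from a common problem of size $n-1$ by removing one row and one column.

There are at most $n^2$ pairs, so $\|\Gamma\|_{L^2}\le4n^{2/r}\Delta_r=4\varepsilon_n$. Hence $\mathsf K(f)\le C\tau^{-2}\varepsilon_n=C\varepsilon_n^{1/3}\to0$.

*Step 4. Second differences for one sample.* Keep $o=\bar n$ and use only new observations as further extra rows. Their number $\ell$ is now arbitrary, and $\Gamma$ is bounded for fixed $n$. Divide the expected inequality of Lemma 2.3 by $\ell^2$ and let $\ell\to\infty$. This gives $A_n\ge0$, so $\kappa_f(S)=0$. ∎

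### 2.3 An Ehrhard Inequality on Poisson Space

Second-order Poincaré inequalities (Chatterjee, 2009; Last et al., 2016) give normal limits when second differences are small. The next theorem bounds them from one side only.

**Theorem 2.5.** *Let $E$, $\lambda$, $f$ and $h_{\pm1}\colon E\to[-\frac14,\frac14]$ depend on $n$, where $E$ is finite and $f$ has polynomial growth. Put $h_0=(h_{-1}+h_1)/2$. Suppose that $\sup_n\|h_{\pm1}\|_2<\infty$ and*
$$(1+\mathsf V(f))^5\,\mathsf L(f)^2\to0,\qquad\mathsf K(f)\to0.$$
*If $f(\mathrm{Poi}((1+h_j)\lambda))\Rightarrow F_j$ for $j=-1,0,1$, then (2.2) holds.*

We adapt the proof of Ehrhard's inequality by Borell (2003), in the stochastic spirit of van Handel (2018) and Shenfeld and van Handel (2018). We use controlled Poisson processes as in Klartag and Lehec (2019). Two additional ingredients are needed: a control of bounded energy, and a substitute for the midpoint of two configurations.

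Let $\Pi$ be a Poisson process on $[0,1]\times E\times[0,2]$ with intensity $dt\otimes\lambda\otimes dy$. For a predictable rate $\rho=\rho_t(x)$, let $\eta_t[\rho]$ consist of the $E$-coordinates of the atoms $(t',x,y)$ with $t'\le t$ and $y\le\rho_{t'}(x)$. We call $\rho$ *admissible* if $\frac12\le\rho\le\frac32$ and $\int_0^1\|\rho_t-1\|_2^2\,dt\le C$ almost surely.

*Proof.* Suppose that (2.2) fails. In Steps 1–3 we construct a coupling under which $f$ violates midpoint convexity with probability bounded away from zero. In Steps 4–5 we show that this is impossible.

*Step 1. Value functions.* Choose $R$ large and $w>0$ small such that
$$\Phi^{-1}\big(F_0(z_0+3w)+\Phi(-R)\big)<\tfrac12\sum_{j=\pm1}\Phi^{-1}\big(\Phi(R)F_j(z_j)\big).\tag{2.5}$$
Let $\Theta$ equal $R$ on $(-\infty,0]$, equal $-3R$ on $[w,\infty)$, and be affine on $[0,w]$. Put
$$f_{\pm1}:=\Theta(f-z_{\pm1}),\qquad f_0:=\max\big(\Theta(f-z_0-2w),-R\big).$$
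If $f_{-1}(S_{-1})+f_1(S_1)>2f_0(S_0)$, then $f_{\pm1}(S_{\pm1})>-3R$ and $f_0(S_0)<R$. Consequently
$$f_{-1}(S_{-1})+f_1(S_1)>2f_0(S_0)\quad\Longrightarrow\quad f(S_{-1})+f(S_1)-2f(S_0)<-2w.\tag{2.6}$$

With $\eta'\sim\mathrm{Poi}((1-t)(1+h_j)\lambda)$, define
$$u_j(t,S):=\Phi^{-1}\big(\mathbb E\,\Phi(f_j(S+\eta'))\big)\in[-3R,3R],\qquad\sigma_j(x):=D_xu_j.$$
The backward equation and Taylor's formula give
$$\partial_tu_j=-\sum_x\lambda_x(1+h_j)\big(\sigma_j-\tfrac12u_j\sigma_j^2+O(|\sigma_j|^3)\big).\tag{2.7}$$
The law of $\eta'$ has a density of bounded second moment with respect to that of $\eta''\sim\mathrm{Poi}((1-t)\lambda)$. Therefore
$$|D_xu_j(t,S)|^4\le C\,\mathbb E|D_xf(S+\eta'')|^4.\tag{2.8}$$

*Step 2. The coupling.* We construct three processes $\eta^j_t=\eta_t[\rho^j]$ by feedback, evaluating $u_j$ and $\sigma_j$ at the current state of $\eta^j$. Write
$$\bar u=\tfrac12(u_1+u_{-1}),\quad U=\bar u-u_0,\quad s=\max_j|\sigma_j|,$$
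$$\bar\sigma=\tfrac12(\sigma_1+\sigma_{-1}),\quad\zeta=\tfrac12(\sigma_1-\sigma_{-1}),\quad\omega=\bar\sigma-\sigma_0.$$
By (2.5), $\liminf_nU_0>0$. Our controls are
$$\gamma:=-\bar u\,\sigma_0,\qquad\beta:=-\tfrac12(u_1-u_{-1})\bar\sigma+(1-\tfrac12\bar u)\zeta.\tag{2.9}$$
They satisfy $|\gamma|+|\beta|\le C_Rs$, where constants $C_R$ depend only on $R$.

Fix $\Lambda>0$. Let $t^*$ be the first time at which $\int_0^t\|s\|_2^2\,dt'$ reaches $\Lambda$, or $t^*=1$ if there is none. Set both controls to zero after $t^*$, and also at those $x$ where $C_Rs(x)>\frac14$. For $\theta\in[-1,1]$ define, using left limits,
$$\rho^\theta:=1+h_0+\gamma+\theta\big(\tfrac12(h_1-h_{-1})+\beta\big),\qquad\eta^\theta_t:=\eta_t[\rho^\theta].$$
The construction is well defined because $\Pi$ has finitely many atoms. All $\rho^\theta$ are admissible, with a constant depending on $R$ and $\Lambda$.

A point $x$ is added to both $\eta^j$ and $\eta^k$ at rate $\lambda_x\min(\rho^j,\rho^k)$. Combine this with (2.7). For $\chi\in C^3(\mathbb R^3)$, the drift of $\chi(u_{-1},u_0,u_1)$ before $t^*$ equals
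$$\sum_x\lambda_x\Big(\sum_j\partial_j\chi\,\big[(\gamma+j\beta)\sigma_j+\tfrac12u_j\sigma_j^2\big]+\tfrac12\sum_{j,k}\partial_{jk}\chi\,\sigma_j\sigma_k\Big)+O(\mathcal R_t),$$
where $\mathcal R_t:=\sum_x\lambda_x(s+|h_{-1}|+|h_1|)s^2$. In this formula we may use the untruncated controls (2.9), because $s^2\le4C_Rs^3$ wherever they were truncated.

The error is negligible. By the Cauchy–Schwarz inequality, (2.8) and Lemma A.1,
$$\mathbb E\int_0^{t^*}\mathcal R_t\,dt\le C\sum_j\mathbb E\Big(\int_0^1\|\sigma_j\|_4^4\,dt\Big)^{1/2}\le C\,\mathsf L(f)^2\to0.$$

Now use the identity
$$\tfrac14(u_1\sigma_1^2+u_{-1}\sigma_{-1}^2)=\tfrac12\bar u(\bar\sigma^2+\zeta^2)+\tfrac12(u_1-u_{-1})\bar\sigma\zeta$$
and insert (2.9). For $\chi\in C^3(\mathbb R)$ we obtain, up to $O(\mathcal R_t)$,
$$\text{drift of }\chi(u_0)=\big(\tfrac12\chi''+(\tfrac12u_0-\bar u)\chi'\big)\|\sigma_0\|_2^2,\tag{2.10}$$
$$\text{drift of }\chi(U)=\chi'\cdot\big(\tfrac12U\|\sigma_0\|_2^2+\|\zeta\|_2^2\big)+\tfrac12(\chi''+\bar u\chi')\|\omega\|_2^2.\tag{2.11}$$

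*Step 3. Bounded energy and violation of convexity.* Take $\chi(y)=e^{(9R+2)y}$. Dynkin's formula and (2.10) give $\mathbb E\int_0^{t^*}\|\sigma_0\|_2^2\,dt\le C_R+o(1)$. Then (2.11) gives a bound of the same form for $\zeta$ and $\omega$, and hence for $s$. As $C_R$ does not depend on $\Lambda$,
$$\limsup_n\mathbb P(t^*<1)\le C_R/\Lambda.$$

Next take $\chi(y)=y_+^4e^{3Ry}$. It satisfies $y\chi'(y)\ge0$ and $\chi''\ge3R\chi'\ge0$, so (2.11) is non-negative. Thus
$$\chi(U_0)-o(1)\le\mathbb E\,\chi(U_{t^*})\le\chi(6R)\big(\mathbb P(t^*<1)+\mathbb P(U_1>0)\big).$$
Fix $\Lambda$ so large that this forces $\liminf_n\mathbb P(U_1>0)>0$. Write $\eta^\theta$ for the terminal configuration $\eta^\theta_1$. By (2.6),
$$\liminf_n\ \mathbb P\big(f(\eta^{-1})+f(\eta^1)-2f(\eta^0)<-2w\big)>0.\tag{2.12}$$

*Step 4. Smoothing.* Put $V:=1+\mathsf V(f)$ and $L:=\mathsf L(f)$. We have $L>0$, since $f$ is not constant by (2.12). Choose
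$$\alpha:=(L/V)^{2/7},\qquad\tau:=\alpha^2,\qquad\delta:=1/\lceil\alpha^{-3}\rceil.$$
By hypothesis, $\alpha V=(V^5L^2)^{1/7}\to0$.

Let $PH(S):=\mathbb EH(S'+\eta')$ be the Mehler operator. Here $S'$ retains each point of $S$ with probability $1-\tau$, and $\eta'\sim\mathrm{Poi}(\tau\lambda)$ is independent. It preserves $\mathrm{Poi}(\lambda)$ and satisfies $DP=(1-\tau)PD$. Moreover,
$$PD_xH(S)=\mathbb E\Big[H(S'+\eta')\Big(\frac{\eta'(x)}{\tau\lambda_x}-1\Big)\Big],$$
so Bessel's inequality gives $|DPH|^2\le\tau^{-1}P|H|^2$.

Put $\bar f:=P^2f$. Applying these facts to $H=D_xf$ gives $|D_xD^k\bar f|^2\le\tau^{-k}P^2|D_xf|^2$ for $k=0,1,2$. Hence
$$\mathsf V(D^k\bar f)\le\tau^{-k/2}V,\qquad\mathsf L(D^k\bar f)\le\tau^{-k/2}L,\qquad\mathsf K(\bar f)\le\mathsf K(f).\tag{2.13}$$
The operator $P$ multiplies the $k$-th chaos by $(1-\tau)^k$, and $\mathsf V(f)^2$ is the sum over $k$ of $k$ times the squared norm of that chaos (see Last and Penrose, 2018). Therefore $\mathbb E(f-\bar f)(\eta)^2\le2\tau V^2$. Lemma A.1 then gives
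$$\mathbb E|f-\bar f|(\eta^\theta)\le C\alpha V,\qquad\mathbb E\,\kappa_{\bar f}(\eta^\theta)\le C\,\mathsf K(f).\tag{2.14}$$

*Step 5. Convexity along the coupling.* Let $q:=\frac12(h_1-h_{-1})+\beta$ and $v:=\int_0^1q_t\,dt$. Then $\|v\|_2\le C$ and $\|v\|_\infty\le1$. Let $\theta\in\delta\mathbb Z\cap[-1,1)$. The configurations $\eta^{\theta+\delta}$ and $\eta^\theta$ both arise from $\eta_1[\min(\rho^\theta,\rho^{\theta+\delta})]$ by *adding* points, at rates $\delta q_+$ and $\delta q_-$ respectively. Apply Lemma A.2(ii) to both and subtract. Then move the base point to $\eta^\theta$ by Lemma A.2(i), applied to $DH$. This gives
$$H(\eta^{\theta+\delta})-H(\eta^\theta)=\delta\,DH(\eta^\theta)[v]+\mathcal E_\theta(H),$$
$$\mathbb E|\mathcal E_\theta(H)|\le C\big(\delta^{1/2}\mathsf L(H)+\delta^{3/2}\mathsf L(DH)+\delta^2\mathsf V(DH)\big).$$
For $H=\bar f$ and $H=D\bar f$, (2.13) and $L=\alpha^{7/2}V$ yield
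$$\delta^{-1}\mathbb E|\mathcal E_\theta(H)|\le C\big(\delta^{-1/2}\tau^{-1/2}L+\delta^{1/2}\tau^{-1}L+\delta\tau^{-1}V\big)\le C\alpha V.$$

Put $y_\theta:=\bar f(\eta^\theta)$ and $y'_\theta:=D\bar f(\eta^\theta)[v]$. We have shown that
$$y_{\theta+\delta}-y_\theta=\delta y'_\theta+\mathcal E_\theta(\bar f),\qquad y'_{\theta+\delta}-y'_\theta\ge-C\delta\,\kappa_{\bar f}(\eta^\theta)-C|\mathcal E_\theta(D\bar f)|.$$
Up to the errors $\mathcal E_\theta(\bar f)$, the quantity $y_1+y_{-1}-2y_0$ equals $\delta\sum_{0\le\theta<1}(y'_\theta-y'_{\theta-1})$. Therefore
$$y_1+y_{-1}-2y_0\ge-C\sum_\theta\big(\delta\,\kappa_{\bar f}(\eta^\theta)+|\mathcal E_\theta(\bar f)|+|\mathcal E_\theta(D\bar f)|\big).$$
The sum has $2/\delta$ terms. With (2.14) we conclude that
$$\mathbb E\big(f(\eta^{-1})+f(\eta^1)-2f(\eta^0)\big)_-\le C\big(\mathsf K(f)+\alpha V\big)\to0.$$
This contradicts (2.12). ∎

## 3 Normal Limits under Vanishing Skewness or Semi-concavity

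A law of the form (1.1) is normal when $\psi$ is affine. Convexity allows this to be detected by a single number.

**Theorem 3.1 (Third moment theorem).** *Let $a_n=\mathbb EM_n$ and $b_n^2=\operatorname{Var}M_n>0$. Assume (J), and let $|T_n|^3$ be uniformly integrable. Then $\liminf_n\mathbb ET_n^3\ge0$, and the following are equivalent.*

*(i) $T_n$ converges in distribution to $\mathcal N(0,1)$.*

*(ii) $\mathbb ET_n^3\to0$.*

*(iii) The medians of $T_n$ tend to $0$.*

*Proof.* By Theorem 2.1, each subsequence has a further subsequence with limit $\psi(Z)$, of mean $0$ and variance $1$. Along it, the third moments tend to $\mathbb E\psi(Z)^3$ and the medians tend to $\psi(0)$. Both vanish if $\psi$ is affine.

Suppose that $\psi$ is not affine. Then $\psi(0)<0$ by Jensen's inequality. It remains to show that $\mathbb E\psi(Z)^3>0$, a fact going back to van Zwet (1964). Let $Z_1,Z_2$ be independent $\mathcal N(0,\frac12)$ variables, and put $\xi_\pm=\psi(Z_1\pm|Z_2|)$. Since $Z_1+Z_2$ and $Z_1-Z_2$ are independent and standard normal,
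$$2\,\mathbb E\psi(Z)^3=\operatorname{Cov}\big(\xi_++\xi_-,\ (\xi_+-\xi_-)^2\big).$$
Both arguments are non-decreasing in $Z_1$, so their covariance given $|Z_2|$ is non-negative. Their conditional means are non-constant, non-decreasing functions of $|Z_2|$, so these have positive covariance. ∎

The second criterion uses the primal problem. As a minimum over permutations, $M_n$ inherits semi-concavity from the cost. This pushes the limit towards a concave function of a Gaussian, and only normal laws are of both types.

**Theorem 3.2 (Semi-concave models).** *Let $a_n$ be a median of $M_n$ and $b_n>0$ its interquartile range, and assume (J). Suppose that each $M_n$ is a limit in distribution of $\kappa_n$-semi-concave functions of standard Gaussian vectors, of any dimensions, where $\kappa_n=o(b_n)$. Then $T_n$ converges in distribution to $Z/(2\Phi^{-1}(3/4))$.*

*Proof.* Pass to a subsequence along which $T_n\Rightarrow F$ and the quartiles of $T_n$ converge to $q$ and $q+1$. Let $\xi$ denote the limit variable. By Theorem 2.1(ii), its distribution function satisfies (2.2) with $F_j=F$.

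We claim the same for $-\xi$. A convex function is a pointwise limit of smooth convex functions with bounded derivatives. So we may replace $M_n$ by $H(G)$, where $G$ is a standard Gaussian vector and $H$ has bounded third derivatives and $\nabla^2H\le2\kappa_n\mathrm{Id}$. Let $E$ index the coordinates of $G$, let $\lambda\equiv m$, and put
$$f(S):=\big(a_n-H((S-m)/\sqrt m)\big)/b_n.$$
Fix $n$ and let $m\to\infty$. The law of $f(\eta)$ tends to that of $(a_n-H(G))/b_n$. By Taylor's formula, $\mathsf V(f)$ stays bounded, $\mathsf L(f)\to0$ and $\limsup\mathsf K(f)\le2\kappa_n/b_n$. Theorem 2.5, with $m=m_n$ large enough, proves the claim.

We have $\mathbb P(\xi\le q)\ge\frac14$ and $\mathbb P(\xi\ge q+1)\ge\frac14$. If $F(z)=1$ for some real $z$, bisection in (2.2) would give $F(q)=1$, which is impossible. Thus $F<1$, and by symmetry $F>0$. So $\Phi^{-1}\circ F$ is finite and concave on $\mathbb R$, and by the claim it is also convex. It is therefore affine, and the median and the interquartile range determine it. ∎

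## 4 Level and Power of Matching Tests

Calibration by simulated or estimated quantiles usually assumes that the limit law is continuous at the critical value. Under (J), only one point can fail this.

**Corollary 4.1 (Regularity).** *Assume (J), and let $T_n$ converge to a non-degenerate law on $\mathbb R$ with distribution function $F$ and left endpoint $z_*\ge-\infty$. Then $F$ is continuous and strictly increasing on $(z_*,\infty)$, and the limit stochastically dominates a non-degenerate normal law. For $0<\alpha<1-F(z_*)$, the test that rejects when $T_n$ exceeds a consistent estimate of $F^{-1}(1-\alpha)$ has asymptotic level exactly $\alpha$.*

*Proof.* A non-constant $\psi$ in (1.1) is continuous, is strictly increasing where it exceeds its infimum, and lies above a line of positive slope. ∎

Part (ii) of Theorem 2.1 gives information on power even when the limit law is unknown.

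**Corollary 4.2 (Monotone local power).** *In the two-sample problem, let $\mathcal X=\mathcal Y$ and $\mu=\nu$, let $c$ be symmetric, and assume (J). Let $g$ be a score on $\mathcal X$. Suppose that, for every $\theta\in\mathbb R$, we have $T_n\Rightarrow F_\theta$ when*
$$X_i\sim(1+\theta g/\sqrt n)\mu,\qquad Y_i\sim(1-\theta g/\sqrt n)\mu.$$
*Then, for every $z$, the limiting power $1-F_\theta(z)$ is a non-decreasing function of $|\theta|$. In particular, the test is asymptotically unbiased against these alternatives.*

*Proof.* Exchanging the samples gives $F_\theta=F_{-\theta}$. Suppose that $F_\theta(z)>0$, as otherwise there is nothing to prove. Repeated use of (2.2) gives $F_{t\theta}(z)\ge F_\theta(z)$ for all dyadic $t\in[-1,1]$. The laws of the data at $\theta$ and $\theta'$ have limiting total variation distance $O(|\theta-\theta'|)$. So $F_\theta(z)$ is continuous in $\theta$, and the inequality extends to all $t\in[-1,1]$. ∎

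## 5 Examples

### 5.1 Bounded Costs and Moment Conditions

Assumption (J) holds in each of the following cases.

(a) $0\le c\le1$ and $b_n/n^{3/7}\to\infty$.

(b) $0\le c\le1$, $b_n\to\infty$ and $V_n=O(b_n)$.

(c) $c\in L^r(\mu\otimes\nu)$ and $\sqrt n\,\Delta_r=O(b_n)$ for a fixed $r>4$.

For (a) and (b), note that $\Delta_r\le2$ for all $r$, and take $r=4+\log n$. In (c) we have $\varepsilon_n=O(n^{2/r-1/2}b_n)$.

Case (a) contains the two-sample setting of Hundrieser et al. (2022) for equal sample sizes, without continuity or Donsker assumptions. It also gives an approximation that is uniform over all problems.

**Corollary 5.1.** *Let $W_2$ be the quadratic Wasserstein distance between laws on $\mathbb R$. As $n\to\infty$,*
$$\sup_{c,\mu,\nu}\ \inf_\psi\ W_2\big(\sqrt n\,\mathrm{OT}_c(\hat\mu_n,\hat\nu_n),\ \psi(Z)\big)\to0.$$
*The supremum is over all spaces, all measures and all measurable costs with values in $[0,1]$. The infimum is over convex non-decreasing $\psi$.*

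*Proof.* By the bounded differences inequality, the variables $(M_n-\mathbb EM_n)/\sqrt n$ are uniformly sub-Gaussian. Any sequence of problems therefore has a subsequence along which they converge in $W_2$. Apply Theorem 2.1(i) to this subsequence. ∎

### 5.2 Wasserstein Costs in the Plane

**Theorem 5.2 (All laws occur).** *Let $\psi$ be as in (1.1) and $p\ge1$. There are measures $\mu,\nu$ on a fixed bounded subset of $\mathbb R^2$, depending on $n$, and constants $a_n,b_n$ such that, for $c(x,y)=|x-y|^p$, Assumption (J) holds and $T_n$ converges in distribution to $\psi(Z)$.*

*Proof.* First let $\mu$ be uniform on $\{0,1\}$ and $\nu$ uniform on $[-\frac12,\frac12]$. With $\psi'$ the right derivative, put
$$b_n=\sqrt{n/2},\qquad w(y)=\min\big(\psi'(ny/b_n),\log n\big),\qquad c(x,y)=(x-1\{y\le0\})\,w(y).$$
Since $|c|\le\log n$, (J) holds with $r=4+\log n$. Let $K=\sum_iX_i$ and $N=\#\{j:Y_j\le0\}$. It is optimal to match the ones to the $K$ smallest $Y_j$, so
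$$M_n=\sum_{j\le K}w(Y_{(j)})-\sum_{j\le N}w(Y_{(j)}).$$
The ratio $(K-N)/b_n$ converges in distribution to $Z$. For each $C$, we have $\max_{|i|\le Cb_n}|nY_{(N+i)}-i|/b_n\to0$ in probability. Thus $M_n/b_n$ is asymptotically a Riemann sum of the monotone function $\psi'$, and it converges in distribution to $\psi(Z)-\psi(0)$.

To pass to the plane, send $x$ to $(x,0)$. Send $y$ to a point whose distance from $(x,0)$ is $(1+c(x,y)/n)^{1/p}$ for both $x=0$ and $x=1$. Such a point exists for large $n$. The new cost is $1+c/n$, which only changes $a_n$ and $b_n$. ∎

### 5.3 Functional Data

**Theorem 5.3.** *Let $\mu=\nu$ be a fixed Gaussian measure with infinite-dimensional support on a separable Hilbert space, and let $c(x,y)=\|x-y\|^2$. Then $\mathrm{OT}_c(\hat\mu_n,\hat\nu_n)$, centered at its median and divided by its interquartile range, converges to a non-degenerate normal law.*

*Proof.* We check the hypotheses of Theorem 3.2. Truncating the Karhunen–Loève expansions shows that $M_n$ is a limit of $C$-semi-concave functions of Gaussian vectors. Moreover, $|M_k-M_{k-1}|\le\max_{i,j\le n}c(X_i,Y_j)$. Gaussian tails thus give $\Delta_r\le C\log n$ for $r=4+\log n$. It therefore suffices to show that $b_n/(n^{3/7}\log n)\to\infty$. We use the coupling method of Chatterjee (2019).

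Fix $d$, and let $M_n^{(d)}$ be the matching cost of the projections onto the first $d$ principal components. These projections have a bounded density. For small $t>0$, a given projected $X_i$ therefore has a projected $Y_j$ within distance $tn^{-1/d}$ with probability at most $\frac1{16}$. By Markov's inequality, $M_n^{(d)}\ge\frac12t^2n^{1-2/d}$ with probability at least $\frac78$.

Multiply the first $d$ centered components of all observations by $1-\alpha/\sqrt n$. For a small constant $\alpha>0$, this changes the law of the data by at most $\frac18$ in total variation. Using the old optimal permutation, the new cost satisfies $M_n'\le M_n-\alpha n^{-1/2}M_n^{(d)}$.

Let $q_n$ be the lower quartile of $M_n$. If $b_n<\frac12\alpha t^2n^{1/2-2/d}$, then $\mathbb P(M_n'<q_n)\ge\frac34-\frac18$. The total variation bound gives $\mathbb P(M_n'<q_n)\le\frac14+\frac18$, a contradiction. Hence $b_n\ge\frac12\alpha t^2n^{1/2-2/d}$, and any $d\ge29$ completes the proof. ∎

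### 5.4 Duality Alone Does Not Suffice

Kantorovich duality writes $M_n$ as the supremum of an empirical process. This does not explain Theorem 2.1, as two examples show. In both, resampling one observation changes the statistic by at most $1$, and $N$ denotes a $\mathrm{Bin}(n,\frac12)$ variable.

**Example 5.4 (General function classes).** Let the $X_i$ be uniform on $[0,1]$. The supremum of $\sum_i1_A(X_i)$ over sets $A\subset[0,\frac12]$ with at most $n/2$ elements equals $\min(N,\lfloor n/2\rfloor)$. After normalization, its limit is $\min(Z,0)$, which is not of the form (1.1).

**Example 5.5 (Stratified sampling).** On the cycle $\mathbb Z/n\mathbb Z$ with the graph distance as cost, let $Y_j=j$, and let the $X_i$ be independent and uniform on $\{i,i+1\}$. Every feasible flow across the edge $(i,i+1)$ has the form $t-1\{X_i=i+1\}$, with $t$ independent of $i$. Hence $M_n=\min(N,n-N)$, and the limit is $-|Z|$. Thus independence and bounded influences do not suffice if the observations have different laws.

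## A Appendix

We use the notation of Section 2.3. Constants depend only on the constants in the definition of admissibility and in the hypotheses. For admissible $\rho$ put
$$W_t[\rho]:=\exp\Big(\int_0^t\sum_x\lambda_x(\rho_{t'}(x)-1)\,dt'-\sum_{(t',x)}\log\rho_{t'}(x)\Big),$$
where the last sum runs over the jumps of $\eta[\rho]$ up to time $t$.

**Lemma A.1 (Change of intensity).** *For every real $q$, we have $\mathbb E\sup_tW_t[\rho]^q\le C_q$. Under $\mathbb Q:=W_1[\rho]\,\mathbb P$, the process $\eta_t[\rho]$ is a Poisson process of rate $\lambda$ with respect to the filtration of $\Pi$, and the atoms of $\Pi$ above the graph of $\rho$ keep their intensity. Moreover, $\mathbb E|\xi|\le C(\mathbb E_{\mathbb Q}\xi^2)^{1/2}$ for every random variable $\xi$.*

*Proof.* The process $W_t^q$ is the product of an exponential martingale and
$$\exp\int_0^t\sum_x\lambda_x\big(\rho^{1-q}-\rho+q(\rho-1)\big)\,dt'.$$
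The term in brackets is $O_q((\rho-1)^2)$, so this factor is bounded above and below. Hence $\mathbb EW_1^q\le C_q$ for all $q$. Doob's $L^2$ inequality, with the bound for $2q$, controls the supremum. The statements on $\mathbb Q$ are Girsanov's theorem for point processes and Watanabe's characterization (Brémaud, 1981). The last bound is the Cauchy–Schwarz inequality. ∎

**Lemma A.2 (Adding points).** *Let $\rho$ and $\rho+p$ be admissible, where $p\ge0$ and $\int_0^1\|p_t\|_2^2\,dt\le C\delta^2$. Put $\xi_t:=\eta_1[\rho+p1_{[0,t]}]$. For every $H$ of polynomial growth with values in a Euclidean space,*

*(i)* $\ \mathbb E\sup_t|H(\xi_t)-H(\xi_0)|\le C\big(\delta^{1/2}\mathsf L(H)+\delta\,\mathsf V(H)\big)$,

*(ii)* $\ \mathbb E\big|H(\xi_1)-H(\xi_0)-DH(\xi_0)\big[\int_0^1p_t\,dt\big]\big|\le C\big(\delta^{1/2}\mathsf L(H)+\delta^{3/2}\mathsf L(DH)+\delta^2\mathsf V(DH)\big)$.

*Proof.* Let $\mathbb Q=W_1[\rho]\,\mathbb P$, and put
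$$W^{(t)}:=W_1[\rho+p1_{[0,t]}]=W_t[\rho+p]\,W_1[\rho]/W_t[\rho].$$
For a function $G\ge0$,
$$\int_0^1G(\xi_t)\,dt\le\sup_t\frac1{W^{(t)}}\cdot\int_0^1W^{(t)}G(\xi_t)\,dt.$$
By Lemma A.1, the supremum has bounded moments of all orders, and the last integral has $\mathbb P$-mean $\mathbb EG(\eta)$. The Cauchy–Schwarz inequality gives
$$(\mathbb E+\mathbb E_{\mathbb Q})\Big(\int_0^1G(\xi_t)\,dt\Big)^{1/2}\le C\,(\mathbb EG(\eta))^{1/2}.\tag{A.1}$$

Write $\xi_t=\xi_0+I_t$. The process $I$ has intensity $\lambda p$ under $\mathbb Q$. We claim that it keeps this intensity after conditioning on $\xi_0=\eta_1[\rho]$. Indeed, the martingale $\mathbb Q(\xi_0=S\mid\mathcal F_t)$ is a function of $t$ and $\eta_t[\rho]$. It has finite variation and no jump in common with $I$. Its product with the compensated version of $I$ is therefore a $\mathbb Q$-martingale, which proves the claim.

It follows that
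$$H(\xi_t)-H(\xi_0)=N_t+\int_0^tDH(\xi_{t'})[p_{t'}]\,dt',\tag{A.2}$$
where $N$ is a martingale under $\mathbb Q(\,\cdot\mid\xi_0)$. Doob's inequality, the Itô isometry, the Cauchy–Schwarz inequality and (A.1) yield
$$\mathbb E_{\mathbb Q}\sup_t|N_t|^2\le4\,\mathbb E_{\mathbb Q}\int_0^1\sum_x\lambda_xp_t(x)|D_xH(\xi_t)|^2\,dt\le C\delta\,\mathsf L(H)^2.$$
Hence $\mathbb E\sup_t|N_t|\le C\delta^{1/2}\mathsf L(H)$ by Lemma A.1. The integral in (A.2) has norm at most $C\delta(\int_0^1|DH(\xi_t)|^2dt)^{1/2}$, so (A.1) gives (i).

By (A.2), the quantity in (ii) is at most $\mathbb E|N_1|+C\delta\,\mathbb E\sup_t|DH(\xi_t)-DH(\xi_0)|$. Applying (i) to $DH$ completes the proof. ∎
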